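\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bz}{\mathbf z}
\newcommand{\bv}{\mathbf v}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\sL}{\mathsf L}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\begin{center}
{\bf\Large On the validity of the Boltzmann equation\\ for infinite range potentials}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent ABSTRACT. We study the Boltzmann--Grad limit for classical particles whose pair potential does not vanish at large distances. If the potential is smooth, bounded and decays like a fourfold exponential, the correlation functions converge to the solution of the nonlinear Boltzmann equation without angular cutoff, as long as this solution is regular. The interaction is not truncated, and it need not be radial, repulsive or stable. The proof rests on a convergence estimate which is uniform over potentials of slowly diverging range. The same estimate covers power law tails truncated at a slowly diverging distance.

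\tableofcontents

\section{Introduction}

The derivation of the Boltzmann equation from Newtonian mechanics began with the theorem of Lanford \cite{La}, which concerns hard spheres and a fraction of the mean free time. Smooth potentials were taken up by King \cite{Ki} and later by Gallagher, Saint-Raymond and Texier \cite{GST}. Pulvirenti, Saffirio and Simonella \cite{PSS} then reached all stable radial potentials of finite range.

For hard spheres, Deng, Hani and Ma \cite{DHM} removed the restriction to short times: the limit holds as long as the kinetic solution remains regular. Two recent preprints carry this over to potentials. The one by OpenAI \cite{OA} treats the class of \cite{PSS}, without a rate. Deng, Jiang and Wu \cite{DJW} treat a class of repulsive potentials, with a polynomial rate.

In all these works the potential $\Phi$ vanishes outside a fixed ball. The limiting equation, however, makes sense more generally. It reads
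\begin{equation}\label{BE}
\begin{gathered}
(\partial_t+v\cdot\nabla_x)f=Q_\Phi(f,f),\\
Q_\Phi(f,g)(v)=\int_{\R^3}dv_*\int_{V^\perp}db\;|V|\,\big\{f(v')g(v_*')-f(v)g(v_*)\big\},
\end{gathered}
\end{equation}
where $V=v-v_*$, and $v',v_*'$ are the incoming velocities of the collision with outgoing velocities $v,v_*$ and outgoing impact parameter $b$. When the range is infinite, $b$ runs over a whole plane and the gain and loss terms are separately infinite. This is the equation without angular cutoff. Its derivation is left open in \cite[Section 9]{PSS}, and so is the simpler problem of a range diverging slowly with the number of particles.

The results known in this direction are linear. Desvillettes and Pulvirenti \cite{DP} treat a Lorentz gas with truncated power laws, and Egginton and Theil \cite{ET} a tagged particle in an ideal background. Ayi \cite{Ay} treats a tagged particle in an interacting gas at equilibrium, for potentials decaying like a threefold exponential. Le Bihan \cite{LB} derives the linearized equation for truncated power laws.

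Here we derive the nonlinear equation \eqref{BE} for a fixed potential of infinite range, on the whole interval of regularity of the solution (Theorem \ref{T1}). To our knowledge no such result was available, even for short times. The potential must be bounded and decay like a fourfold exponential. We also treat a slowly diverging range (Theorems \ref{T2} and \ref{T3}). Untruncated power laws remain open.

Two difficulties arise. At range $R$ the collision rate is of order $R^2$, so that any fixed time contains an unbounded number of mean free times. Moreover, most collisions produce extremely small deflections. The recollision estimates of \cite{OA} use a lower bound on the deflection outside a small set of scattering data, and \cite{DJW} assumes a lower bound on the force. We need estimates which do not depend on the scattering at all.

The expansion of cumulants through successive time layers is due to \cite{DHM}. The way in which we cancel isolated collision histories comes from Pulvirenti and Simonella \cite{PS}, and the integration over relative translations of clusters from Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}. An exact inclusion--exclusion formula, a second finer time scale and a separate treatment of crowded groups appear also in \cite{OA}. The new ingredients are a norm which tests observables against arbitrary rigid groups of particles, and a bound on multiple recollisions which uses only Galilei invariance.

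Sections \ref{S2} and \ref{S3} introduce the system and the expansion, and Section \ref{S4} states the results. Sections \ref{S5} and \ref{S6} contain the volume estimates. They are applied to a diverging range in Section \ref{S7}, and the truncation is removed in Section \ref{S8}. The Appendix constructs regular solutions of \eqref{BE}.

\section{The Hamiltonian system}\label{S2}

We consider particles of unit mass in $\R^3$, with states $z_i=(x_i,v_i)$. In macroscopic variables they obey
\begin{equation}\label{Newton}
\dot x_i=v_i,\qquad \dot v_i=-\frac1\e\sum_{j\ne i}\nabla\Phi\Big(\frac{x_i-x_j}\e\Big).
\end{equation}
The potential is even and of class $C^2$, and for some $\alpha>2$
\begin{equation}\label{decay}
|\nabla^k\Phi(q)|\le C\langle q\rangle^{-\alpha-k},\qquad k=0,1,2,
\end{equation}
where $\langle q\rangle=(1+|q|^2)^{1/2}$. The flow is then globally defined.

\head{Notation.} Bold letters denote collections of variables, and $|\bv|^2=\sum_i|v_i|^2$. We set
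\[
\mu=\e^{-2},\qquad \ell=\log\log\log(1/\e),\qquad \|f\|_*=\int\sup_x|f(x,v)|\,dv .
\]

\subsection{Statistical description}

The initial configuration $\omega_0$ is a Poisson point process with intensity $\mu f_0$, where $f_0\geq0$ is integrable. This is the grand canonical form of the Boltzmann--Grad scaling. We call $N$ the number of particles and $\omega_t$ the configuration at time $t$. The {\em correlation functions} $F_j$ are defined by
\[
\E\sum_{i_1,\dots,i_j\ {\rm distinct}}\psi\big(z_{i_1}(t),\dots,z_{i_j}(t)\big)=\mu^j\int\psi\,F_j(t).
\]
In particular $F_j(0)=f_0^{\otimes j}$.

\subsection{The two--body scattering}

In microscopic units the relative motion is $\ddot q=-2\nabla\Phi(q)$. We recall the following facts, valid under \eqref{decay} \cite[Section XI.2]{RS}. For $V\ne0$ and $b\perp V$ there is a unique orbit asymptotic to $b+\sigma V$ as $\sigma\to+\infty$. For almost all $(b,V)$ it is asymptotic to a line also as $\sigma\to-\infty$, with velocity $V'$ and impact parameter $b'$. One has $|V'|=|V|$, and $(b,V)\mapsto(b',V')$ preserves $|V|\,db\,dV$. In \eqref{BE} we put $v'=(v+v_*+V')/2$ and $v'_*=(v+v_*-V')/2$.

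\begin{lem}\label{Lscat}
$|V|\,|V'-V|\le C\langle b\rangle^{-\alpha}$.
\end{lem}

\pf If $|V|^2\le C_1\langle b\rangle^{-\alpha}$, use $|V'-V|\le2|V|$. Otherwise follow the orbit from $\sigma=+\infty$. As long as $|q-b-\sigma V|\le\frac12\langle b+\sigma V\rangle$, two integrations of the force give
\[
|\dot q-V|\le C\langle b\rangle^{-\alpha}|V|^{-1},\qquad |q-b-\sigma V|\le C\langle b\rangle^{-\alpha}|V|^{-2}\langle b+\sigma V\rangle .
\]
For $C_1$ large these bounds therefore hold for all $\sigma$. \qed

Joining $V$ to $V'$ by an arc of the sphere, we see that \eqref{BE} converges absolutely if $f,g$ and their velocity gradients have Gaussian bounds.

\section{The cumulant hierarchy}\label{S3}

In this section and in Sections \ref{S5}--\ref{S7} the potential is a function $\Phi_\e$ which may depend on $\e$. It is even, of class $C^2$, bounded by a constant $M$, and supported in $|q|\le R$, where
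\[
R=\ell^{1/9},\qquad r=2R\e .
\]
Two particles are {\em in contact} if their distance is at most $r$. The {\em clusters} in a time interval are the connected components of the graph of the pairs which are in contact at some time of the interval.

\head{The saturated dynamics.} Fix a smooth bounded function $\chi$ with $\chi(u)=u$ for $|u|\le20M$. We replace the potential energy by
\[
U=\sum_i\chi\Big(\frac12\sum_{j\ne i}\Phi_\e\Big(\frac{x_i-x_j}\e\Big)\Big),
\]
and call $T_s$ the corresponding flow, for any number $n$ of particles. It has three properties:
\begin{itemize}
\item[(a)] it preserves volume and commutes with the Galilei transformations;
\item[(b)] two sets of particles at distance larger than $r/2$ do not interact;
\item[(c)] $|\bv|^2$ changes by at most $Cn$.
\end{itemize}
Until Section \ref{S74}, $\omega_t$ and $F_j$ refer to this dynamics. There we show that it coincides with \eqref{Newton} with high probability.

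\subsection{Series solution}

A {\em kernel} of degree $h$ is a bounded symmetric function $\phi$ on $(\R^6)^h$. It defines the observable $O_\phi(\omega)=\sum_{H\subset\omega,\,|H|=h}\phi(\bz_H)$. Given a duration $s$ and $n\ge h$, we set
\begin{align*}
\sM_n\phi(\bz)&=\sum_{|H|=h}\ \sum_{H\subset B\subset\{1,\dots,n\}}(-1)^{n-|B|}\,\phi\big((T_s\bz_B)_H\big),\\
\sR_n\phi(\bz)&=\sum_{|H|=h}\mathbf 1\{\hbox{every cluster of $\bz$ in $[0,s]$ meets $H$}\}\,|\phi|\big((T_s\bz)_H\big).
\end{align*}
The particles of $H$ are called {\em roots}. By M\"obius inversion,
\begin{equation}\label{Mob}
O_\phi(T_s\omega)=\sum_nO_{\sM_n\phi}(\omega).
\end{equation}

Let $f(t)$ be a function with $f(0)=f_0$, which will be the kinetic solution. For $p\le h$ we set
\[
\sP_p\phi(z_1,\dots,z_p)=\frac{\mu^{h-p}}{(h-p)!}\int\phi(z_1,\dots,z_h)\prod_{i>p}f(z_i)\,dz_i ,
\]
with $f$ taken at the time under consideration. The {\em cumulants} and their pairing with a kernel are
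\[
E_h(t)=\sum_{S\subset\{1,\dots,h\}}(-1)^{h-|S|}F_{|S|}(t,\bz_S)\prod_{i\notin S}f(t,z_i),\qquad
\langle\phi\rangle_t=\frac{\mu^h}{h!}\int\phi\,E_h(t).
\]
Thus $E_0=1$, $E_h(0)=0$ for $h\ge1$, and
\begin{equation}\label{inv}
\E\,O_\phi(\omega_t)=\sum_{p\le h}\langle\sP_p\phi\rangle_t,\qquad
\langle\phi\rangle_t=\sum_{p\le h}(-1)^{h-p}\,\E\,O_{\sP_p\phi}(\omega_t).
\end{equation}
Formally, \eqref{Mob} and \eqref{inv} give $\langle\phi\rangle_{t+s}=\sum_{h'}\langle\sL_{h'}\phi\rangle_t$, where
\begin{equation}\label{L}
\sL_{h'}\phi=\sum_{p\le h}(-1)^{h-p}\sum_n\sP_{h'}\sM_n\sP_p\phi .
\end{equation}
The inner $\sP$ uses $f(t+s)$ and the outer one $f(t)$. We shall only iterate a truncated version of this identity.

\subsection{The first contact expansion}

Split a finite set of particles into {\em bodies}, and let each body evolve by itself. An {\em event} is a first contact between two different bodies. To order the contacts present at the start, we add an {\em initial stage}, in which the particles are frozen and the contact distance grows from $0$ to $r$. For almost all translations of the bodies, no two events are simultaneous.

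At each event we either {\em join} the two bodies or {\em erase} one of them, and then we continue. By (b), joining two bodies does not change their past. A {\em history} is the sequence of events and choices. It is {\em admissible} if no root is erased and every surviving body contains a root. The procedure can also be run backwards in time.

\begin{lem}\label{Lfirst}
Let $B$ run over the unions of bodies which contain the set $H$ of roots. Then
\[
\sum_B(-1)^{\#\,\rm omitted\ bodies}\phi\big((T_s\bz_B)_H\big)
=\sum_{\rm admissible\ histories}(-1)^{\#\,\rm erasures}\,\phi(\hbox{\rm final states of }H).
\]
\end{lem}

\pf The left hand side is a product of differences $\delta_P=(\hbox{with }P)-(\hbox{without }P)$, one for each body $P$ without roots. If there is no event, it vanishes unless all bodies have roots. Otherwise let $P,P'$ meet at the first event. If both have roots, join them. If only $P$ has roots, the two terms of $\delta_{P'}$ correspond to joining $P'$ and to erasing it. If neither has roots, use
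\[
\delta_P\delta_{P'}=\delta_{P\cup P'}-\delta_P|_{P'\ \rm absent}-\delta_{P'}|_{P\ \rm absent}.
\]
Each term has the original form with one body less, and its first event comes later. We conclude by induction. \qed

With single particles as bodies, this is an expansion of $\sM_n\phi$. The union of the surviving bodies is then called the {\em real part}. It evolves by itself, and each of its clusters contains a root. If the real part is given and regarded as one body, what remains is a history in which all other particles get erased. Grouping each surviving body with those erased against it, directly or not, splits a history into {\em components}.

\section{Assumptions and results}\label{S4}

\begin{hyp}\label{H1}
The potential $\Phi\in C^2(\R^3)$ is even, satisfies \eqref{decay}, and
\[
|\Phi(q)|+|\nabla\Phi(q)|\le C\exp\big(-\exp\exp\exp|q|^{10}\big).
\]
\end{hyp}

An example is $\Phi(q)=\exp(-\exp\exp\exp|q|^{12})$. Its force vanishes only at the origin, and the total cross--section is infinite.

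\begin{hyp}\label{H2}
The function $f$ is locally Lipschitz on $[0,T]\times\R^6$, $f(0)=f_0\ge0$, and for some $A,\beta>0$
\[
|f|+|\nabla_{x,v}f|\le A\langle x\rangle^{-4}e^{-\beta|v|^2}.
\]
\end{hyp}

No smallness is required of $A$ or $T$.

\begin{thm}\label{T1}
Assume Hypotheses \ref{H1} and \ref{H2}, and let $f$ solve \eqref{BE} on $[0,T]$. Then, for every $j$ and all small $\e$, the correlation functions of the system \eqref{Newton} satisfy
\begin{equation}\label{rate}
\sup_{0\le t\le T}\big\|F_j(t)-f(t)^{\otimes j}\big\|_{L^1(\R^{6j})}\le C_j\,e^{-\sqrt\ell}.
\end{equation}
\end{thm}

We deduce this from the following uniform statement.

\begin{thm}\label{T2}
Let $\Phi_\e\in C^2(\R^3)$ be even, bounded by $M$ and supported in $|q|\le\ell^{1/9}$. Let $f$, which may depend on $\e$, satisfy Hypothesis \ref{H2} and
\begin{equation}\label{resid}
\big\|(\partial_t+v\cdot\nabla_x)f-Q_{\Phi_\e}(f,f)\big\|_*\le e^{-\ell}\qquad\hbox{on }[0,T].
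\end{equation}
Then \eqref{rate} holds for the system \eqref{Newton} with potential $\Phi_\e$. The constant and the threshold on $\e$ depend only on $j,A,\beta,M,T$.
\end{thm}

No bound on the derivatives of $\Phi_\e$ enters. Even for a fixed finite range the statement is new when the potential is not radial or not stable.

\subsection{An example of initial datum}

Let $f_0\ge0$ be such that, for some $\lambda_0,\beta_0>0$,
\begin{equation}\label{anal}
Y=\sum_{\kappa\in\mathbb N^6}\frac{\lambda_0^{|\kappa|}}{\kappa!}\,\sup_{x,v}e^{\beta_0(|x|^2+|v|^2)}|\partial^\kappa f_0|<\infty .
\end{equation}
Any finite mixture of Gaussians will do. Fix an even smooth function $\zeta$, equal to $1$ on $|q|\le1/2$ and supported in $|q|\le1$.

\begin{thm}\label{T3}
Assume \eqref{decay} and \eqref{anal}. There is $T>0$ such that \eqref{BE} has a solution $f$ satisfying Hypothesis \ref{H2}. If $Y$ is small enough, $T$ is arbitrary. Moreover, let $R_\e\to\infty$ with $R_\e\le\ell^{1/9}$. Then, for the system with potential $\Phi(q)\zeta(q/R_\e)$, $F_j(t)\to f(t)^{\otimes j}$ in $L^1$, uniformly on $[0,T]$.
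\end{thm}

Thus Theorem \ref{T1} is unconditional for these data. The last assertion applies to $\Phi=\langle q\rangle^{-\alpha}$ for every $\alpha>2$.

\subsection{General strategy of the proof}

We cut the time into $L\approx\ell^{9/20}$ layers and iterate \eqref{L} down to time zero, where the cumulants vanish. Each term carries a sequence of degrees which ends at zero. Let $h^*$ be the largest.

-- Crossing a layer costs a constant to the power $h^*$ (Section \ref{S5}).

-- In some layer the degree drops by at least $h^*/L$. A drop comes either from a small consistency error or from a recollision.

-- Each unit of this drop gains a factor $e^{-c\ell}$ (Sections \ref{S6} and \ref{S71}). Since $\ell/L^2\to\infty$, the gain beats the cost.

\section{Short time estimates}\label{S5}

Fix a final time $t\le T$ and put
\[
L=\lceil\ell^{9/20}\rceil,\qquad\tau=t/L,\qquad t_k=k\tau,\qquad\eta=\frac{\beta}{32L},\qquad J=\lceil\log^{1/2}\mu\rceil .
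\]
In Sections \ref{S5}--\ref{S7}, $C,c$ denote positive constants depending only on $A,\beta,M,T$. We fix a constant $\theta>0$, small compared with all the $1/C$ below. The letter $K$ denotes constants which may depend also on $\theta$. We always take $\e$ small. Since $2/9<9/40$,
\begin{equation}\label{small}
(R^2\tau+J\mu r^3)\,\eta^{-1/2}\to0 .
\end{equation}
All durations are at most $\tau$. All the functions used in an operator $\sP$ are bounded by $Ce^{-\beta|v|^2/2}$.

To each event of a history we associate the relative translation of the two bodies concerned. Together with the translations of the surviving bodies, these vectors are coordinates, with unit Jacobian, for the translations of the original bodies.

\begin{lem}\label{Lvol}
Split $n$ particles into bodies, and fix all velocities and the relative positions inside each body. Summed over the histories with $k$ events, the volume of the $k$ relative translations is at most
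\[
C^ne^{\eta|\bv|^2}(n\theta/\mu)^k .
\]
\end{lem}

\pf By (c), the sum of the squared velocities never exceeds $\mathcal E=|\bv|^2+Cn$. The relative translations for which a given pair $i,i'$ enters into contact during $ds$ have volume at most $\pi r^2|v_i-v_{i'}|\,ds$. The sum over pairs is at most $Cr^2n\sqrt{n\mathcal E}\,ds$. The whole initial stage contributes $Cr^3n^2$. There are three choices at each event, and the events are ordered. Integrating from the last event to the first and using \eqref{small}, we obtain
\[
\frac1{k!}\Big(C(r^2\tau+r^3)\,n\sqrt{n\mathcal E}\Big)^k\le\Big(\frac{n\theta}\mu\Big)^k\frac{(\eta n\mathcal E)^{k/2}}{k!}\le\Big(\frac{n\theta}\mu\Big)^ke^{n+\eta\mathcal E}.
\]
\qed

We use two norms on kernels of degree $h$. The first is
\[
|\phi|_\lambda=\frac{\mu^h}{h!}\int|\phi|\,e^{-\lambda|\bv|^2}d\bz .
\]
The second, $\|\phi\|_\lambda$, is the least constant such that, for every $\bz$ and every partition of the particles into $\nu$ bodies,
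\begin{equation}\label{norm}
\int_{\R^{3\nu}}|\phi(\bz+a)|\,da\le\|\phi\|_\lambda\,e^{\lambda|\bv|^2}(h\theta/\mu)^\nu .
\end{equation}
Here $\bz+a$ is obtained by translating each body rigidly in space.

\begin{lem}\label{Lnorm}
For $0\le\lambda\le\beta/8$,
\begin{equation}\label{N1}
\begin{gathered}
\|\sM_n\phi\|_{\lambda+\eta},\ \|\sR_n\phi\|_{\lambda+\eta}\le C^n\|\phi\|_\lambda,\\
\|\sP_p\phi\|_\lambda\le C^h\theta^{h-p}\|\phi\|_\lambda,\qquad
|\phi|_{\beta/4}\le(C\theta)^h\|\phi\|_\lambda .
\end{gathered}
\end{equation}
For $\beta/4\le\lambda\le\beta/2$,
\begin{equation}\label{N2}
|\sM_n\phi|_{\lambda+2\eta}\le C^n\theta^{n-h}|\phi|_\lambda,\qquad|\sP_p\phi|_\lambda\le C^h|\phi|_\lambda .
\end{equation}
For a duration $w$, one may replace $\theta$ in \eqref{N2} by $\theta_w=(R^2w+\mu r^3)\eta^{-1/2}$.
\end{lem}

\pf Fix bodies $P_1,\dots,P_\nu$ and the set $H$ in the definition of $\sM_n$. If $P_i$ has no root, then for any function $G$
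\[
\sum_{B_i\subset P_i}(-1)^{|P_i\setminus B_i|}G(B_i)=\sum_{\emptyset\ne B_i\subset P_i}(-1)^{|P_i\setminus B_i|}\big(G(B_i)-G(\emptyset)\big).
\]
So the sum over $B$ is a signed sum of at most $2^n$ expressions as in Lemma \ref{Lfirst}, with nonempty bodies $B_i\subset P_i$. Integrate the translations of the surviving bodies by \eqref{norm} and (c), and the others by Lemma \ref{Lvol}. This gives the bound on $\sM_n$. For $\sR_n$ we argue in the same way with the history in which we always join.

For $\sP_p$, regard each integrated particle as a body, and use $h^{h-p}/(h-p)!\le e^h$ and $(h/p)^p\le e^h$. The case $\nu=h$ of \eqref{norm} gives the bound on $|\phi|_{\beta/4}$.

For \eqref{N2}, expand $\sM_n\phi$ by Lemma \ref{Lfirst} and fix $H$ and the real part $B$. By Lemma \ref{Lvol}, the erased particles contribute $C^n(n\theta/\mu)^{n-|B|}$. By (a) and (c) we may use the final states of $B$ as variables. Run the procedure backwards on $B$, with $H$ as one body, always joining. It ends with a single body, so that $B\setminus H$ contributes $C^n(n\theta/\mu)^{|B|-h}$. Each step costs $\eta$ in the Gaussian weight. Since $n^{n-h}/(n-h)!\le e^n$, the bound follows. The bound on $\sP_p$ is immediate, and the last assertion follows from the proof of Lemma \ref{Lvol}. \qed

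\head{Chains.} A {\em base kernel} of degree $j$ is $\mu^{-j}\psi$, where $|\psi|\le1$ and $\psi$ vanishes unless all $|x_i|\le\varrho$, for some $\varrho\ge1$. Its {\em weight} is $W=(\varrho^3/\theta)^j$. In Section \ref{S72} we also allow $j=1$ and any bounded $\psi$ with $\sup_v\int|\psi|\,dx\le1$, taking $\varrho=1$.

A {\em chain} is a kernel obtained from a base kernel by successive operations $\sP,\sM,\sR$. At most $4L$ of them are {\em evolution steps} $\sM$ or $\sR$, and each of these moves the time of the kernel back by its duration. The {\em size} $\fn$ is the sum of the degrees of all the successive kernels. If $\mathfrak p$ variables have been integrated in all, \eqref{N1} gives, for a fixed constant $C_0\ge1$,
\begin{equation}\label{b}
\|\phi\|_{\beta/8}\le\fb(\phi):=W\,C_0^{\fn}\,\theta^{\mathfrak p}.
\end{equation}

\section{The geometry of recollisions}\label{S6}

\subsection{Crowded events}

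Divide a layer into $J$ equal {\em slabs}. Consider $n$ particles which form one cluster in the layer. Run the procedure backwards from the end of the layer, starting from single particles and always joining. An event is {\em isolated} if it does not belong to the initial stage, and neither of its two particles has any contact between the event and the end of its slab. Otherwise it is {\em crowded}.

\begin{lem}\label{Lcrowd}
Modulo translations, the integral of $e^{-\beta|\bv|^2/16}$ over the clusters with at least $u$ crowded events is at most $C^n(n\theta/\mu)^{n-1}e^{-\ell u/4}$.
\end{lem}

\pf By (a) and (c) we may use the states at any time as variables. Put $\gamma=(\log J)^{-1/2}\le2e^{-\ell/2}$ and $y=\max(2,\gamma n)$. The {\em rank} of a slab is $n$ minus the number of clusters in that slab.

Suppose that some slab has rank at least $y$. Start from the end of that slab, run the procedure backwards to the beginning of the layer, and then run it forwards with the resulting bodies. There are $n-1$ events. The first $\lceil y\rceil$ occur in the initial stage or in the slab. By \eqref{small}, each of them gains a factor $1/J$ in the proof of Lemma \ref{Lvol}. Splitting the events into three ordered groups costs $C^ne^{2\eta|\bv|^2}$. After summing over the slab, the gain is $J^{1-y}\le J^{-\gamma n/2}\le e^{-\ell n}$.

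Suppose now that all ranks are less than $y$, and use the procedure which defines the crowded events. Those of the initial stage gain $1/J\le\sqrt\gamma$. If $\gamma n\le2$ there are no others, since they would force rank two. If $\gamma n>2$, at most $2\gamma n$ particles have already had a contact in the current slab. They are determined by the earlier events, and a crowded event involves one of them. By Cauchy--Schwarz, the sum of $|v_i-v_{i'}|$ over such pairs is at most $C\sqrt\gamma\,n\sqrt{n\mathcal E}$. Each crowded event thus gains $C\sqrt\gamma$, and there are at most $2^n$ ways to prescribe which events are crowded. \qed

\subsection{Cycles}

A {\em pattern} for $n\ge2$ particles on $[t',t]\subset[0,T]$ consists of at most $5L$ consecutive time intervals and, in each, a partition into groups. Each group evolves by itself. The resulting flow satisfies (a) and (b), and it changes $|\bv|^2$ by at most $CLn$. Any set of particles can be evolved by itself with the restricted pattern.

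Fix $s_0\in[t',t]$ and $j$ {\em observed} particles. Two disjoint sets are {\em linked at time $s$} if they are in contact at that time when each is evolved by itself from $s_0$. Let $\Gamma$ be the graph of the contacts during $[s_0,t]$, with the observed particles identified to one vertex. For $\Lambda^2\ge CLn$, let $\mathcal D$ be the set of states at time $s_0$ with $|\bv|\le\Lambda$ and the following properties.
\begin{enumerate}
\item Every particle is connected to an observed one by contacts during $[t',t]$. The observed particles lie in $|x|\le\varrho$ at time $t$.
\item There are disjoint {\em blocks} of particles, each of which, evolved by itself, is connected by contacts during $[t',s_0]$. There is a forest on the blocks whose edges are links at times $\le s_0$.
\item If the blocks are contracted in $\Gamma$ and the edges of the forest are added one by one, at least $\rho$ of them close a cycle.
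\end{enumerate}

\begin{lem}\label{Lcycle}
\[
\mu^{n-j}|\mathcal D|\le\varrho^{3j}(nR\Lambda)^{Cn}\,\e^{\rho/(C\log n)}.
\]
For $j=1$, the indicator of the ball may be replaced by a weight $|\psi|$ with $\sup_v\int|\psi|\,dx\le\varrho^3$.
\end{lem}

\pf Call {\em spare} the forest edges which close a cycle. We may assume that their number is $\rho$. Add a fictitious particle at rest at the origin. Regard the condition on each observed particle as a link with it at time $t$, called an {\em anchor}, with $\varrho$ in place of $r$. Form the following ordered list of links:
\begin{itemize}
\item[(i)] the backward events inside each block, followed by the forest edges which are not spare;
\item[(ii)] the forward events of the whole system from $s_0$, followed by the anchors;
\item[(iii)] the backward events of the whole system from $s_0$.
\end{itemize}
In the procedures we start from single particles and always join. Each side of a link is connected by earlier links of the list, and the whole list connects all particles to the origin. The spare edges form a forest on the sets connected by (i). The two sides of each spare edge are connected by (i) and (ii). We fix these combinatorial data, for which there are at most $n^{Cn}$ choices.

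All speeds are at most $2\Lambda$. We round the time of each ordinary link towards $s_0$, on a grid of step $r/(4\Lambda)$ containing $s_0$. This replaces $r$ by $2r$.

\head{Unions.} Starting from single particles, we unite sets two at a time until one is left. For each union, take as coordinates the relative position $a$ and velocity $u$ at time $s_0$ of two reference particles. The Jacobian is one. By Galilei invariance, a link at time $s$ with one side in each set reads
\[
|a+(s-s_0)u-y|\le2r ,
\]
where $y$ depends only on the coordinates of earlier unions. We integrate from the last union to the first. We sum over grid times only for the links that we use, and we drop all other constraints.

Put $\delta=\e^{1/2}$. A {\em single} union uses one link, and contributes
\[
Cr^3\Lambda^3\cdot\Lambda/r\le(CR\Lambda)^4\mu^{-1}.
\]
A {\em double} union uses two links whose times differ by at least $\delta$, and contributes
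\[
Cr^6\delta^{-3}(\Lambda/r)^2\le(CR\Lambda)^4\mu^{-1}\e^{1/2}.
\]
For an anchor, $r^3\cdot\Lambda/r$ is replaced by $\varrho^3$, and the missing $\mu^{-1}$ is supplied by the factor $\mu^{-j}$ in the statement. There are $n$ unions, so it remains to find the gain.

Choose a maximal family of spare edges whose times are at distance at least $\delta$ from each other and from $s_0$. Suppose that it has fewer than $\rho/2$ elements. Make single unions along (i), then along all spare edges, then along the rest of the list, skipping the links which are already internal. More than $\rho/2$ times are confined to $\delta$-neighbourhoods of $s_0$ and of the other times. This gains $(Cn\delta)^{\rho/2}$, which suffices.

\head{Producing double unions.} Otherwise keep only this family of spare edges. Any two of them may be used in a double union, and so may one of them and a link of (ii). Make single unions along (i).

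Put $d=2\lceil\log_2(n+1)\rceil$. We go through (ii) while maintaining the following property: the multigraph formed by the spare edges between different sets has no cycle of length at most $d$. This holds at the start. A graph on at most $n+1$ vertices with all degrees at least three has such a cycle. Hence, under our property, any $k$ sets span at most $2k$ spare edges.

Let the next link join two different sets. Unite them, by a double union if a spare edge also joins them and by a single one otherwise. Every short cycle now passes through the new set. As long as there is one, contract it: make single unions along its edges until two sets remain, and make a double union with the last two edges. At the end the property is restored.

Suppose that this round contains $k$ double unions. If $k=0$, no spare edge has become internal. If $k\ge1$, the new set consists of at most $2+dk$ old sets, so at most $(4+2d)k$ spare edges have become internal. At the end of (ii) all spare edges are internal. We have therefore made at least $\rho/(8+4d)$ double unions. We finish with single unions along (iii). The construction depends only on the combinatorial data and on the chosen family, and the bound follows.

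If $j=1$, all spare edges are internal before the anchor is reached. The anchor then enters a single union, where we integrate $|\psi|$ in $a$ at fixed $u$. \qed

\section{Proof of Theorem \ref{T2}}\label{S7}

\subsection{The gain in one layer}\label{S71}

Consider a layer of duration $s\le\tau$ which starts at $t_{k-1}$. Let $g_n(s)$ be the correlation functions at its end for the Poisson state with intensity $\mu f(t_{k-1})$. (This is a finite signed measure if $f$ changes sign.) Put $g=g_1$. For a kernel of degree $n$, $\frac{\mu^n}{n!}\int\phi\,g_n=\sum_{n'}\sP_0\sM_{n'}\phi$, so \eqref{N2} gives
\begin{equation}\label{gn}
|g_n|\le C^ne^{-\beta|\bv|^2/2}.
\end{equation}
We allow the inner $\sP$ in \eqref{L} to use any function $\tilde f$, and we put $\fe=g(s)-\tilde f$.

\begin{prop}\label{P1}
Suppose $\|\fe\|_*\le e^{-c\ell}$. Let $\phi$ be a chain at the end of the layer, of degree $h$ and size $\fn$, and let $m=h-h'\ge1$. If $\fn\le m\log^{1/10}\mu$ and $\log\fn\le\log^{1/20}\mu$, then
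\[
|\sL_{h'}\phi|_{\beta/4}\le C^he^{-c'\ell m}\,\fb(\phi),
\]
where $c'>0$ depends only on $c$.
\end{prop}

\pf We estimate $I=\frac{\mu^{h'}}{h'!}\int\Xi\,\sL_{h'}\phi$ for a symmetric $\Xi$ with $|\Xi|\le e^{-\beta|\bv|^2/4}$. The $h'$ arguments of $\Xi$ are called {\em leaves}.

\head{Cancellation.} Expand $\sM_n$ by Lemma \ref{Lfirst} and split the histories into components $\mathcal K$. Let $d\mathcal K$ be the signed measure on components defined as follows. For $n$ particles it has the factor $\mu^n/n!$, the sum over the choices of roots, leaves and history, the sign of the history, and the weight $f(t_{k-1})$ for each particle which is not a leaf. A family of components is {\em compatible} if it combines into one history. Adding a component which has no contact with the others does not affect compatibility.

A component is {\em trivial} if it has one root and no leaf. The integral over a free trivial component gives its root the density $\mu g(s)$. If $\mathcal F$ is the family of nontrivial components and $\mathcal T$ that of trivial ones, write
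\[
\begin{gathered}
\mathbf 1\{\mathcal F\cup\mathcal T\hbox{ compatible}\}=\sum_{\mathcal S\subset\mathcal T}\xi(\mathcal F\cup\mathcal S),\\
\xi(\mathcal F\cup\mathcal S)=\sum_{\mathcal S'\subset\mathcal S}(-1)^{|\mathcal S\setminus\mathcal S'|}\,\mathbf 1\{\mathcal F\cup\mathcal S'\hbox{ compatible}\}.
\end{gathered}
\]
The components of $\mathcal T\setminus\mathcal S$ are free. Their densities $\mu g(s)$ combine with the factors $-\mu\tilde f$ of the inner $\sP$. Hence
\begin{equation}\label{I}
I=\sum_{l,\nu}\frac{\mu^l}{l!\,\nu!}\int\xi(\mathcal K_1,\dots,\mathcal K_\nu)\,\phi(\hbox{roots},z_1,\dots,z_l)\,\Xi(\hbox{leaves})\prod_{i=1}^\nu d\mathcal K_i\prod_{i=1}^l\fe(z_i)\,dz_i ,
\end{equation}
with $h-l$ roots and $h'$ leaves in all. Here $|\xi|\le2^\nu$, and $\xi=0$ unless every trivial component has a contact with another component.

At most $h'$ components have one root and are nontrivial. Let $m_1$ be the number of trivial components, and $m_2$ the number of roots in components with several roots. Then
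\begin{equation}\label{count}
l+m_1+m_2\ge m .
\end{equation}

\head{Errors, large components and crowded events.} Apply \eqref{norm} to $\phi$, taking as bodies the $l$ single particles and the sets of roots of the components. Each of the $l$ particles contributes
\[
h\theta\int\sup_x|\fe|\,e^{\beta|v|^2/8}dv\le Ch\|\fe\|_*^{1/2}.
\]
Consider a component with $n$ particles whose real part has $u$ crowded events. Integrate its erased particles by Lemma \ref{Lvol} and its real part, which is one cluster, by Lemma \ref{Lcrowd}. It contributes at most
\[
\frac{\mu^n}{n!}\,C^n\Big(\frac{n\theta}\mu\Big)^{n-1}e^{-\ell u/4}\,\frac{h\theta}\mu\le h\,(C\theta)^ne^{-\ell u/4}.
\]
From now on let $n$ and $u$ denote the totals over the components. Summing the two exponential series, we see that \eqref{I} converges absolutely and is bounded by $C^h\fb(\phi)$. This remains true after inserting the factor $\|\fe\|_*^{-l/2}\,2^n\,e^{\ell u/8}$. The terms with $l\ge m/3$, or $n\ge\ell m$, or $u\ge m/12$ therefore satisfy the required bound.

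\head{The remaining terms.} Expand by Lemma \ref{Lfirst} also every $\sM$ in the chain $\phi$, and take absolute values. In each evolution step, the surviving and the erased bodies are groups which evolve by themselves. For a step $\sR$ there is one group. A particle which takes no part in a step is made to move freely.

Each term is then described by a pattern on at most $\bar n=\fn+\ell m$ particles, and there are at most $\bar n^{CL\bar n}$ terms. Each particle has weight at most $C\mu e^{-\beta|v|^2/4}$, in terms of its velocity at $t_{k-1}$. Take as observed particles those of the base kernel. In each step every particle is connected to a root by contacts, so property 1 of Lemma \ref{Lcycle} holds. Moreover, the $h$ arguments of $\phi$ are connected to the observed particles by contacts after the layer. We check properties 2 and 3 with $\rho\ge m/(12J)$. By \eqref{count} there are two cases.

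If $m_1\ge m/3$, let $s_0$ be the end of the layer and take the components as blocks. Their contact graph has a spanning forest with at least $m_1/2$ edges. Each edge closes a cycle, because each component has a root.

If $m_2\ge m/3$, at least $m/6$ backward events in the real parts join two bodies which both contain roots. Let $m_I$ of them lie in the slab $I$, and let $u_I$ be the number of crowded events there. The events of the initial stage are crowded, so $\sum_I(m_I-u_I)\ge m/6-u\ge m/12$. Choose a slab with $m_I-u_I\ge m/(12J)$, and let $s_0$ be its end.

Adding to $\Gamma$ all the events of this slab closes at least $m_I$ cycles. Adding only the isolated ones therefore closes at least $m_I-u_I$ cycles. The isolated events concern disjoint pairs, which move freely between the event and $s_0$. They form the required forest, with single particles as blocks.

We apply Lemma \ref{Lcycle}, and sum over $s_0$ and over dyadic values of $\Lambda$ against the Gaussian weight. The remaining terms are bounded by
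\[
W\exp\Big(CL\bar n\log(\bar nLR)-\frac{m\log\mu}{CJ\log\bar n}\Big)\le W\exp\big(-m\log^{2/5}\mu\big).
\]
Since $W\le\theta^{-\fn}\fb(\phi)$, this is at most $e^{-\ell m}\fb(\phi)$. \qed

\subsection{Comparison with the kinetic equation}\label{S72}

\begin{lem}\label{Lcons}
$\|g(\tau)-f(t_k)\|_*\le e^{-c\ell}$ for $k=1,\dots,L$.
\end{lem}

\pf Shift $t_{k-1}$ to zero. Let $S_w$ be the free transport of functions and $T^0_w$ the free flow. Define
\[
\mathcal Q_w(g)(z_1)=\mu\int\big\{g^{\otimes2}(T_{-w}(z_1,z_2))-g^{\otimes2}(T^0_{-w}(z_1,z_2))\big\}\,dz_2 .
\]
The norm $\|\cdot\|_*$ is computed by testing against bounded $\psi$ with $\sup_v\int|\psi|\,dx\le1$. Apply \eqref{Mob} with duration $w$ to $\phi=\mu^{-1}\psi$, and average over the state at time $s$.

The term $n=1$ gives $S_wg(s)$. The terms $n\ge3$ are $O(\theta_w^2)$ by \eqref{N2} and \eqref{gn}. In the term $n=2$, replacing $g_2$ by $g\otimes g$ gives $\mathcal Q_w(g(s))$. The error in this replacement is $\sL_0\sM_2\phi$, for the layer $[0,s]$ and $\tilde f=g(s)$. Here $\fe=0$, and Proposition \ref{P1} bounds the error by $Ke^{-c_1\ell}$, with a constant $c_1\in(0,1]$. Choose $w=\tau/\lceil e^{c_1\ell/2}\rceil$. Writing $O_*$ for a bound in $\|\cdot\|_*$, we obtain
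\begin{equation}\label{step}
g(s+w)=S_wg(s)+\mathcal Q_w(g(s))+O_*(\ell^Ce^{-c_1\ell}).
\end{equation}

The integrand of $\mathcal Q_w$ vanishes unless the pair has a contact during the step. At either end of the step, this confines the relative position to a volume $C(r^2w|V|+r^3)$. Use the invariance of volume in relative coordinates, and cut the velocities at $\ell^{2/3}$. For $f,g$ bounded by $Ce^{-\beta|v|^2/2}$ we get
\begin{equation}\label{lip}
\|\mathcal Q_w(g)-\mathcal Q_w(f)\|_*\le CwR^2\ell^{2/3}\|g-f\|_*+O(e^{-\ell}).
\end{equation}
The same bound holds for $wQ_{\Phi_\e}$, by the invariance of $|V|\,db\,dV$.

We claim that $f$ also satisfies \eqref{step}. Pairs which are in contact at an end of the step, for the interacting or the free motion, contribute $O_*(\mu r^3)$. For the other pairs with a contact, write $x_1-x_2=\e b+s'V$, with $b\perp V$, $|b|\le2R$ and $s'\in[0,w]$. Then $\mu\,dx_2=|V|\,db\,ds'$, and the scattering is completed within the step. The initial velocities are thus $v',v_*'$, and the initial positions are within $r+Cw\langle\bv\rangle$ of $x_1$. The bound on $\nabla_xf$ gives
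\[
\mathcal Q_w(f)=wQ_{\Phi_\e}(f,f)+O_*(R^2w^2+\mu r^3).
\]
By \eqref{resid} and Hypothesis \ref{H2}, $\partial_tf$ and $v\cdot\nabla_xQ_{\Phi_\e}(f,f)$ are $O_*(R^2)$. The Duhamel formula and \eqref{lip} for $wQ_{\Phi_\e}$ now give
\[
f(s+w)=S_wf(s)+wQ_{\Phi_\e}(f,f)(s)+O_*(\ell^Cw^2+e^{-\ell}).
\]
This proves the claim.

Finally, $S_w$ preserves $\|\cdot\|_*$, and $\tau R^2\le1$. Iterating \eqref{step} and \eqref{lip} over the $\lceil e^{c_1\ell/2}\rceil$ steps yields the bound $\ell^Ce^{-c_1\ell/2}e^{C\ell^{2/3}}$. \qed

Proposition \ref{P1} therefore applies to every layer, with $\tilde f=f(t_k)$.

\subsection{Truncation and iteration}

Put $a_L=\lceil\log^2\mu\rceil$ and $a_{k-1}=a_k^{10}$. Then $\log a_0\le C(\log\log\mu)^2$. In this section a chain at time $t_k$ has at most $3(L-k)+1$ evolution steps.

\begin{prop}\label{P2}
Let $\psi$ be a chain at time $t_k$, of degree $1\le n\le a_k$ and size at most $4n$. For every integer $\bar h\ge\lfloor n/L^2\rfloor$,
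\begin{equation}\label{main}
\big|\E\,O_\psi(\omega_{t_k})-\sP_0\psi\big|\le\mathbf 1_{\bar h\ge1}\,C^nK^{L\bar h}|\psi|_{\beta/4}+\Big((C\theta)^ne^{-c\ell(\bar h+1)/L}+2^{-a_k^2/4}\Big)W .
\end{equation}
In particular,
\begin{equation}\label{apriori}
|\E\,O_\psi(\omega_{t_k})|\le2^{-n}W .
\end{equation}
\end{prop}

The second bound follows from the first with $\bar h=\lfloor n/L^2\rfloor$. Indeed $K^{n/L}\le2^n$, and both $|\psi|_{\beta/4}$ and $|\sP_0\psi|$ are at most $(C\theta)^nW$ by \eqref{N1} and \eqref{b}. We prove the proposition by induction on $k$, using the next lemma. For $k=0$ the left hand side of \eqref{main} vanishes.

\begin{lem}\label{Ltrunc}
Assume \eqref{apriori} at time $t_{k-1}$. Let $\psi$ be a chain at time $t_k$ of size at most $D=a_k^2$. Then
\[
\Big|\E\,O_\psi(\omega_{t_k})-\sum_{n\le D}\E\,O_{\sM_n\psi}(\omega_{t_{k-1}})\Big|\le2^{-D/2}W .
\]
\end{lem}

\pf Let $\mathcal G$ be the event that $N+|\bv(0)|^2\le\mu^2$, that all $|x_i(0)|\le\mu^{30D}$, and that no cluster in the layer has more than $D^2$ particles. The first two conditions fail with probability at most $\mu^{-25D}$. The first bounds all speeds by $C\mu$, also when a subset is evolved by itself from any time.

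Suppose that only the third condition fails. Look at the first time, initial stage included, at which a cluster exceeds $D^2$ particles. It provides a set of $n\in(D^2,2D^2]$ particles which forms one cluster when evolved by itself. Thus $\mu\sum_{D^2<n\le 2D^2}O_{\sR_n\phi_0}(\omega_{t_{k-1}})\ge1$, where $\phi_0=\mu^{-1}\mathbf 1\{|x|\le2\mu^{30D}\}$. By \eqref{apriori} and $D\ge\log^4\mu$, we get $\mathbb P(\mathcal G^c)\le\mu^{-20D}$.

Since $\sup|\psi|\le(C\mu)^D$, the two observables in the statement are bounded by $\mu^{2D}(1+N)^D$. By Cauchy--Schwarz, $\mathcal G^c$ contributes at most $\mu^{-D}$.

Cut the layer into at most $T\mu^2+1$ steps of length $w\le\mu^{-2}$. Indicating durations by superscripts, put $\Psi_s=\sum_{n\le D}O_{\sM_n^{t_k-s}\psi}$. On configurations of at most $D$ particles, $\Psi_s\circ T_w=\Psi_{s-w}$. The coefficients of degree at most $D$ in their M\"obius expansions therefore agree, and
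\[
\Psi_s(\omega_s)-\Psi_{s-w}(\omega_{s-w})=\sum_{n\le D<n'}O_{\sM_{n'}^w\sM_n^{t_k-s}\psi}(\omega_{s-w}).
\]
On $\mathcal G$, particles of different clusters cannot interact during a step, whatever subset is evolved, because $C\mu w<r/4$. So only $n'\le D^3$ contributes. Also on $\mathcal G$, any kernel $\phi$ of degree $n'$ satisfies
\[
O_{|\phi|}(\omega_{s-w})\le\sum_{n'\le n''\le n'D^2}O_{\sR_{n''}\phi}(\omega_{t_{k-1}}),
\]
with duration $s-w-t_{k-1}$. To see this, add to each set of $n'$ particles the clusters which meet it in that time interval.

The chains $\sR_{n''}\sM_{n'}\sM_n\psi$ are nonnegative. They have degree $D<n''\le D^5=a_{k-1}$ and size at most $4n''$. We apply \eqref{apriori} and sum over $n,n',n''$ and over the steps. The result is at most $C\mu^2D\,2^{-D}W$. \qed

\noindent{\em Proof of Proposition \ref{P2}.} By \eqref{inv} we must estimate $\sum_{1\le h\le n}\langle\sP_h\psi\rangle_{t_k}$. In each layer $[t_{i-1},t_i]$, $i\le k$, we use \eqref{inv} and Lemma \ref{Ltrunc}. This amounts to iterating \eqref{L} with the sum over $n$ restricted to $n\le a_i^2$.

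The chains met at time $t_i$ have degree at most $a_i$ and size at most $CLa_i\le a_i^2$. There are at most $a_i^{4L}$ of them. The total truncation error is thus at most $2^{-a_k^2/4}W$.

Since the cumulants vanish at time zero, we are left with a sum of numbers
\[
\sL_{h_0}\cdots\sL_{h_{k-1}}\sP_{h_k}\psi,\qquad h_k\ge1,\quad h_0=0,
\]
with truncated operators. Let $h^*=\max_ih_i$. There are at most $C^{Lh^*}$ sequences with given $h^*$. By \eqref{N2}, each $\sL$ has norm at most $K^{h^*}$ from $|\cdot|_\lambda$ to $|\cdot|_{\lambda+2\eta}$, and $\beta/4+2\eta L\le\beta/2$. The sequences with $h^*\le\bar h$ therefore give the first term of \eqref{main}.

Let now $h^*>\bar h$, so that $n\le L^2h^*$. Choose a layer with $m=h_i-h_{i-1}\ge h^*/L$. The kernel at time $t_i$ is a signed sum of chains $\phi$. For each of them, let $\Sigma$ be the sum of the indices of the operators $\sM$ applied after $\sP_{h_k}$. By \eqref{b},
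\[
\sum_\phi2^\Sigma\,\fb(\phi)\le C^{Lh^*}\fb(\sP_{h_k}\psi)\le C^{Lh^*}C^n\theta^{n-h_k}W .
\]
By \eqref{N1},
\[
|\sP_{h_{i-1}}\sM_{n'}\sP_p\phi|_{\beta/4}\le C^{h_i}(C\theta)^{n'}\fb(\phi).
\]
For the chains with $\Sigma>\ell h^*$, we sum this bound over $n'$ and $p$ and gain $2^{-\ell h^*}$ from the previous one. The other chains have size at most $C\ell h^*\le m\log^{1/10}\mu$, so Proposition \ref{P1} applies to them. The last display shows that the terms $n'>a_i^2$, which the truncation omits, contribute at most $C^{h_i}e^{-\ell m}\fb(\phi)$.

In the earlier layers we use \eqref{N2}. Altogether the term is bounded by
\[
K^{Lh^*}e^{-c\ell h^*/L}\,C^n\theta^{n-h_k}W .
\]
Since $h_k\le h^*$ and $\ell/L^2\to\infty$, the sum over the sequences with $h^*>\bar h$ gives the second term of \eqref{main}. \qed

\subsection{Conclusion}\label{S74}

Apply \eqref{main} at $t_L=t$, with $\bar h=0$, to the base kernels of degree $j$ with $\varrho=e^{\sqrt\ell}$. On the set where all $|x_i|\le\varrho$, the $L^1$ norm of $F_j(t)-f(t)^{\otimes j}$ is at most $C_j\varrho^{3j}e^{-c\ell/L}\le C_j/\varrho$.

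On the complement, $f^{\otimes j}$ has $L^1$ norm at most $C_j/\varrho$. So has $F_j$, because $\int_{|x|>\varrho/2}f_0\le C/\varrho$ and, by (c),
\[
\sum_i|x_i(t)-x_i(0)|\le T\sqrt{N(|\bv(0)|^2+CN)}.
\]
This proves \eqref{rate} for the saturated dynamics.

\head{Removal of the saturation.} Take $\psi=\sR_{30}\phi_0$, with duration zero and $\phi_0=\mu^{-1}\mathbf 1\{|x|\le2\mu^2\}$. Then $|\psi|_{\beta/4}\le C\mu^6(\mu r^3)^{29}$. In \eqref{main} choose the largest $\bar h$ with $K^{L\bar h}\le\mu$. Since $\ell/L^2\to\infty$, the terms containing $W$ are smaller than any power of $\e$.

Hence, at any given time, the probability that $30$ particles of the ball $|x|\le2\mu^2$ are connected by contacts is at most $C\mu^8(\mu r^3)^{29}$. Summing over a time grid of step $\mu^{-2}$ gives $C\e^9R^{87}$.

With probability $1-C/\mu$ we also have $N+|\bv(0)|^2\le\mu^2$ and all $|x_i(0)|\le\mu^2$. The particles then remain in the ball, and they move by less than $r/4$ in a step of the grid. Thus, with probability $1-C/\mu$, no particle ever has $29$ others within distance $r/2$. On this event the saturated trajectory solves \eqref{Newton} on $[0,T]$. By Cauchy--Schwarz, the correlation functions of the two dynamics differ by at most $C_j\e$ in $L^1$. Theorem \ref{T2} is proved. \qed

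\section{Infinite range potentials}\label{S8}

We now prove Theorem \ref{T1}. Put $\Phi_\e(q)=\Phi(q)\zeta(q/R)$, with $R=\ell^{1/9}$. These potentials satisfy \eqref{decay} uniformly. By Hypothesis \ref{H1},
\[
|\nabla\Phi|+|\nabla(\Phi-\Phi_\e)|\le\delta\,e^{-|q|}\quad\hbox{for }|q|\ge R/2,\qquad\delta=\exp(-\e^{-10}),
\]
and $\Phi=\Phi_\e$ for $|q|\le R/2$.

\head{The collision operators.} Let $V_\e'$ be the incoming relative velocity for $\Phi_\e$. Hypothesis \ref{H2} gives
\[
\|Q_\Phi(f,f)-Q_{\Phi_\e}(f,f)\|_*\le C\int e^{-\beta|V|^2/2}\,|V|\,|V'-V_\e'|\,db\,dV .
\]
By Lemma \ref{Lscat}, the region $|V|\le\e$ contributes $O(\e^3)$. If $|V|\ge\e$ and $|b|\ge2R$, then $V'_\e=V$, and the proof of that lemma gives $|V||V'-V|\le C\delta\langle b\rangle^{-\alpha}$.

Let $|V|\ge\e$ and $|b|\le2R$. Call $\sigma_*$ the time spent by the truncated orbit in the ball $|q|\le3R$. By the Liouville theorem,
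\[
\int\sigma_*\,e^{-\beta|V|^2/4}|V|\,db\,dV\le CR^3 .
\]
The orbits with $\sigma_*>\e^{-2}$ thus contribute $O(R^3\e^2)$. For the others, follow both orbits backwards. When they reach the ball they differ by at most $C\delta\e^{-2}$. By the Gronwall lemma they differ by at most $\sqrt\delta$ when the truncated one leaves it. Afterwards the velocity of the other changes by at most $C\delta/\e$, as in Lemma \ref{Lscat}.

The total is $O(R^3\e^2)$, so $f$ satisfies \eqref{resid}. Theorem \ref{T2} gives \eqref{rate} for the truncated system.

\head{The particle systems.} Let $\hat T$ and $\hat T^\e$ be the flows \eqref{Newton} for $\Phi$ and $\Phi_\e$, with $n\le\mu^2$ particles. In the supremum norm the two vector fields differ by at most $n\delta/\e$, and their Lipschitz constants are at most $C\e^{-6}$. By the Gronwall lemma, $\hat T^\e_{-t}\hat T_t$ moves each particle by at most $\sqrt\delta$ in phase space. Since the flows preserve volume and $\nabla f_0$ has an integrable envelope,
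\[
\big\|f_0^{\otimes n}\circ\hat T_{-t}-f_0^{\otimes n}\circ\hat T^\e_{-t}\big\|_{L^1}\le\big(\|f_0\|_{L^1}+C\sqrt\delta\big)^n-\|f_0\|_{L^1}^n .
\]
Multiply by $(n/\mu)^j\,e^{-\mu\|f_0\|_{L^1}}\mu^n/n!$ and sum over $n\le\mu^2$. The result is $O(\mu^{j+1}\sqrt\delta)$, while the terms $n>\mu^2$ are exponentially small. The correlation functions of the two systems thus differ by $O(\e)$ in $L^1$, and Theorem \ref{T1} follows. \qed

\section{Concluding remarks}

1. The natural conjecture is that Theorem \ref{T1} holds for all potentials satisfying \eqref{decay}. We do not prove it, even for exponential tails. One of our four exponentials comes from the Gronwall estimate of Section \ref{S8}. The other three come from the balance between Lemma \ref{Lcycle}, which allows only a power of $\log\mu$ slabs, and Lemma \ref{Lcrowd}, which gains only a power of $\log J$ per event. The decay we require is faster than in the linear theorem of \cite{Ay}.

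\medskip
2. Boundedness of the potential enters through property (c) of the saturated dynamics, which replaces stability. Singular cores, allowed in \cite{PSS,OA,DJW}, are not covered here. The rate \eqref{rate} is also much slower than those of \cite{PSS,DJW}. Our theorems extend the class of admissible interactions, and do not contain these finite range results.

\appendix
\section{Appendix (on regular solutions without cutoff)}

We prove Theorem \ref{T3}. Put $\mathfrak m_t=e^{-\beta_0(|x-tv|^2+|v|^2)}$, and let $X$ denote the six commuting fields $\nabla_x$, $\nabla_v+t\nabla_x$. Both $\mathfrak m_t$ and $X$ are preserved by free transport. By Galilei invariance,
\[
XQ_\Phi(f,g)=Q_\Phi(Xf,g)+Q_\Phi(f,Xg).
\]
Introduce the formal power series
\[
\mathcal N_f(\lambda)=\sum_\kappa\frac{\lambda^{|\kappa|}}{\kappa!}\,\|X^\kappa f/\mathfrak m_t\|_\infty .
\]
The product $\mathfrak m_t(x,v)\mathfrak m_t(x,v_*)$ is constant along the arc from $V$ to $V'$. Expressing $\nabla_v$ through $X$ costs a factor $\langle t\rangle$, and $\int\mathfrak m_t\,dv\le C\langle t\rangle^{-3}$. Lemma \ref{Lscat} therefore gives, coefficient by coefficient,
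\[
\mathcal N_{Q_\Phi(f,g)}\le C\langle t\rangle^{-2}\,\partial_\lambda(\mathcal N_f\,\mathcal N_g).
\]
Define
\[
f_1(t)=S_tf_0,\qquad f_n(t)=\sum_{i=1}^{n-1}\int_0^tS_{t-s}\,Q_\Phi(f_i,f_{n-i})(s)\,ds ,
\]
and put $\sigma=\int_0^t\langle s\rangle^{-2}ds$. By induction, $\mathcal N_{f_n}$ is majorized by the term of order $\sigma^{n-1}$ in the solution of
\[
\partial_\sigma y=C\,\partial_\lambda(y^2),\qquad y(0,\lambda)=\frac{Y\lambda_0}{\lambda_0-\lambda}.
\]
By the Cauchy--Kovalevskaya theorem and scaling, the Taylor series of $y$ converges for small $\lambda$ and $\sigma\le c/Y$. Hence $f=\sum_nf_n$ solves \eqref{BE} as long as $\sigma\le c/Y$, and it satisfies Hypothesis \ref{H2} with $\beta=\beta_0/2$. Since $\sigma\le\pi/2$, any finite $T$ is allowed when $Y$ is small.

The potentials $\Phi\,\zeta(\cdot/R_\e)$ satisfy \eqref{decay} uniformly. The same construction thus gives solutions $f^\e=\sum_nf^\e_n$ with uniform bounds, and Theorem \ref{T2} applies to them.

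It remains to show that $f^\e\to f$. For almost all $(b,V)$ the incoming velocities of the truncated problem converge to $V'$. This follows from continuous dependence on bounded time intervals and from the uniform decay of the force outside them. Lemma \ref{Lscat} supplies an integrable majorant. By induction and dominated convergence, $f_n^\e\to f_n$ pointwise and in $L^\infty([0,T];L^1)$. The series converge uniformly in $\e$, so the same holds for $f^\e$. \qed

\end{document}
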